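\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theo}{Theorem}
\newtheorem*{Theo*}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Le}{Lemma}
\newtheorem{Rk}{Remark}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

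\title{The free-fermionic $C^{(1)}_2$ loop model and two independent\\ conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the joint law of the two colors in the free-fermionic $C^{(1)}_2$ loop model. We show that it is encoded by a single determinant, in which red and blue loops carry separate $\SL$ connections. We then prove that the colors decouple at criticality. For the integrable weights on the square lattice, in any bounded simply connected domain, the red loops and the blue loops converge jointly to two independent nested $\CLE$. The convergence holds as curves, locally in the domain. On all isoradial graphs with bounded angles it holds for homotopy classes around finitely many points. This proves, in the free-fermionic regime, a decoupling predicted by Jacobsen and Kondev, and it recovers the joint connectivities that are lost in Melotti's mapping to double dimers.
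\end{abstract}

\section{Introduction}

In 1993 Warnaar and Nienhuis attached a loop model with two colors to the $C^{(1)}_2$ solution of the Yang-Baxter equation \cite{WN}. In this model the dual edges of a quadrangulation are covered by red and blue loops, two strands may cross only when their colors differ, and each loop receives a fugacity $n$. The two colors are tightly bound, since the red edges are exactly those that the blue loops leave free. Jacobsen and Kondev nevertheless predicted, by Coulomb gas arguments, that the colors decouple at large scales \cite{JK}. For $n=2$ they found two free bosons. In today's language, the scaling limit should be a pair of independent conformal loop ensembles $\CLE$ \cite{SW}.

Melotti \cite{Melotti} singled out a \textit{free-fermionic} regime at $n=2$. Up to a factor in each face, its local weights are
\begin{equation}\label{eq:ff}
w_1=a^2,\quad w_2=b^2,\quad w_3=a,\quad w_4=b,\quad w_5=ab,\qquad a^2+b^2=1,
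\end{equation}
and it contains the integrable weights of \cite{WN} for that fugacity. He proved that its star-triangle relation is Kashaev's recurrence, and that the loops of one color are those of a double dimer model. He also observed that this mapping forgets how the loops of the other color are connected, so that it gives no access to the joint connectivities.

Much is now known about a single family of double dimer loops. Kenyon expressed their homotopy classes through determinants twisted by an $\SL$ connection \cite{Kenyon}. In the Temperleyan half-plane, the works of Dub\'edat \cite{Dubedat}, Basok and Chelkak \cite{BC}, and Bai and Wan \cite{BW} show that these classes converge to those of $\CLE$. Convergence as curves was obtained in 2026, for that half-plane \cite{HP} and then by Li for the Aztec diamond \cite{Li}. The loops of the four-state Potts model have also been shown to converge to $\CLE$ \cite{Potts}. All these results concern one family of non-crossing loops. Here we determine the joint limit of two interacting families that cross each other.

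\medskip

Our first result is an exact solution of the two-color model; see Theorem~\ref{theo:det} of Section~\ref{sec:det}.

\begin{Theo*}
For any free-fermionic weights on a planar domain, there is an explicit orthogonal matrix $U$ such that, for any two $\SL$ connections $g^r$ and $g^b$,
\[
\EE\Big[\prod_{\gamma\ \mathrm{red}}\tfrac12\tr g^r(\gamma)\prod_{\gamma\ \mathrm{blue}}\tfrac12\tr g^b(\gamma)\Big]^2
=\frac{\det\big(1+(U\otimes I_4)\diag(g^r_e\otimes g^b_e)\big)}{\det(1+U)^4}.
\]
\end{Theo*}

This determinant does not factor on the lattice, but it does in the scaling limit. This leads to our main result, which is stated precisely as Theorem~\ref{theo:iso} of Section~\ref{sec:iso} and Theorem~\ref{theo:curves} of Section~\ref{sec:curves}.

\begin{Theo*}
Let $\Omega$ be a bounded simply connected domain. Consider the $C^{(1)}_2$ loop model on discrete approximations of $\Omega$ in the square lattice, with the positive integrable weights at $n=2$. Then the red loops and the blue loops converge jointly, as curves and locally in $\Omega$, to two independent nested $\CLE$.

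On arbitrary isoradial graphs with bounded angles and critical weights, the same convergence holds for the homotopy classes of the loops around finitely many points.
\end{Theo*}

No regularity of the boundary is needed. On the way we bound the probability of four arms of one color between scales $r$ and $R$ by $C(r/R)^2\log^4(R/r)$, which has the exponent of $\CLE$.

\medskip

Let us indicate where the ingredients come from. The exact formula extends Kenyon's by means of $\mathrm{Spin}_4=\mathrm{SL}_2\times\mathrm{SL}_2$. This symmetry of two species of fermions is familiar from the Hubbard model \cite{YZ}. The factorization comes from a shuffle identity known for gluon amplitudes \cite{KK}. We identify each factor by comparison with the half-plane, as is also done in \cite{Li}.

For curves, the general scheme is that of \cite{HP,Li}: one bounds the number of crossings, excludes close passages, and uses punctures. The idea of reassigning the two matchings along long strands also appears in \cite{Li}, where it is combined with an explicit transfer matrix for the whole domain. Our estimates are local instead. They rest on the chessboard inequality \cite{FILS}, and on the fact that fermion insertions are bounded for the associated norm. We do not use the results of \cite{HP,Li}.

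The sections are arranged as follows.
\begin{itemize}
\item In Section~\ref{sec:det} we define the model and prove the determinant formula.
\item In Section~\ref{sec:iso} we prove the decoupling of homotopy classes on isoradial graphs.
\item In Section~\ref{sec:curves} we prove the arm estimates and the convergence as curves.
\item Appendices~\ref{app:kernel} and~\ref{app:torus} contain the estimates on the inverse of $1+U$.
\end{itemize}

\section{Two-color loops and a single determinant}\label{sec:det}

\subsection{The model on a discrete domain}

\begin{Def}
A \textit{discrete domain} is a finite plane graph with black and white vertices, whose outer boundary is a simple cycle of black vertices, and whose other edges join a black vertex to a white one. Each inner face is a quadrangle with alternating colors or a triangle with one white vertex. We denote by $E$ the set of black-white edges.

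A \textit{loop configuration} $\sigma$ colors each edge of $E$ red or blue, and joins these edges in pairs by arcs inside each face. Joined edges have the same color, and arcs of the same color do not cross.
\end{Def}

Each quadrangle $f$ carries $a_f,b_f>0$ with $a_f^2+b_f^2=1$. Its ten local configurations have the weights \eqref{eq:ff}:
\begin{center}
\begin{tabular}{l|ccc}
 & arcs turn around & arcs turn around & arcs\\
 & the white vertices & the black vertices & cross\\ \hline
one color & $a_f^2$ & $b_f^2$ & forbidden\\
two colors & $a_f$ & $b_f$ & $a_fb_f$
\end{tabular}
\end{center}
A triangle has weight $1$ for either color. Let $w(\sigma)$ be the product of the local weights and $|\sigma|$ the number of loops. The probability of $\sigma$ is proportional to $2^{|\sigma|}w(\sigma)$.

\subsection{Marks and an orthogonal matrix}

The \textit{reference direction} for crossing an edge of $E$ is the one that leaves its black endpoint on the left. In this direction, a quadrangle is entered through two opposite sides and exited through the other two. A triangle has one side of each kind.

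We account for the factor $2^{|\sigma|}$ by orienting the loops. Each edge then gets a \textit{mark}, which is a subset of $\{A,B\}$. A blue edge is marked $\{A\}$ if its loop crosses it in the reference direction, and $\{B\}$ otherwise. For a red edge the two marks are $\{A,B\}$ and $\emptyset$. Let $S_A$ and $S_B$ be the sets of edges whose mark contains $A$ and $B$ respectively.

For $S\subset E$, put $\omega_f(S)=0$ unless $S$ contains as many entering as exiting sides of $f$. In that case put $\omega_f(S)=a_f$ if $f$ is a quadrangle and $S$ contains exactly two of its sides, which meet at a white vertex; put $\omega_f(S)=b_f$ if they meet at a black vertex; and put $\omega_f(S)=1$ otherwise. Let $\omega(S)=\prod_f\omega_f(S)$. Inspection of the cases gives
\begin{equation}\label{eq:local}
\sum_{\substack{\text{oriented local configurations}\\ \text{at $f$ with given marks}}}(\text{local weight})=\omega_f(S_A)\,\omega_f(S_B).
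\end{equation}
The sum has two terms only when the four marks are equal, and it is then $a_f^2+b_f^2=1$. This is the computation behind \cite[Theorem~1]{Melotti}. It shows that $S_A$ and $S_B$ are independent, with laws proportional to $\omega$.

Draw all the turning arcs smoothly, so that they cross each edge $e$ at a fixed point with a fixed unit tangent in the reference direction. Choose a square root $\eta_e$ of this tangent. If $e$ enters a face and $e'$ exits it, let $U(e',e)$ have modulus $a_f$, $b_f$ or $1$, according to whether the arc turns around a white vertex of a quadrangle, turns around a black vertex, or lies in a triangle. Its sign is $-$ if $\eta_e$, continued along the arc, arrives at $\eta_{e'}$, and $+$ otherwise. The other entries of $U$ are zero. Then $1+U$ is a Kasteleyn matrix of the dimer graph $G^Q$ of \cite{Melotti}.

\begin{Le}\label{le:U}
The matrix $U$ is orthogonal, and its principal minors are $\det U_S=\omega(S)$. The matrix
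\[
\Gamma=(U-1)(U+1)^{-1}
\]
is antisymmetric, with entries in $[-1,1]$.
\end{Le}

\begin{proof}
The matrix $U$ has one block $U_f$ for each face. Follow the four arcs of a quadrangle alternately forwards and backwards. The reference tangent makes one full turn, so the product of the four signs is $-1$, and $U_f$ is orthogonal.

The terms of $\det U_S$ are the coverings of $S$ by disjoint simple closed curves made of turning arcs. Along such a curve through $k$ edges the tangent turns by $\pm2\pi$. The product of the entries therefore has sign $(-1)^{k-1}$, which cancels the signature. Summing the terms gives $\omega(S)$.

In particular $\det(1+U)=\sum_S\omega(S)>0$, and $\Gamma$ is antisymmetric since $U$ is orthogonal. The set $S_A$ is determinantal with kernel $U(1+U)^{-1}=\frac12(1+\Gamma)$. Hence $\frac14(1+\Gamma(e,e')^2)=\PP(e,e'\in S_A)\le\frac12$ for $e\neq e'$.
\end{proof}

Up to signs, $\Gamma$ is the two-point function of the Ising fermion; see \cite{CCK}.

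\subsection{The joint generating function}

Give each edge two matrices $g^r_e,g^b_e\in\SL$. For a loop $\gamma$ of color $c$, let $g(\gamma)$ be the ordered product of the $(g^c_e)^{\pm1}$ along $\gamma$, with exponent $+1$ for the reference direction. Put
\[
\tau(g)=\EE\Big[\prod_{\gamma}\tfrac12\tr g(\gamma)\Big],
\]
where the product runs over the loops of both colors.

\begin{Theo}\label{theo:det}
For every discrete domain and all free-fermionic weights,
\begin{equation}\label{eq:det}
\tau(g)^2=\frac{\det\big(1+(U\otimes I_4)\diag(g^r_e\otimes g^b_e)\big)}{\det(1+U)^4}.
\end{equation}
\end{Theo}

\begin{proof}
\textbf{Step 1: a spin character.} The marks index a basis of $V=\bigwedge\C^2$. Its even part $V^r$ is spanned by the red marks and its odd part $V^b$ by the blue ones. The space $V$ is the spin module of $W=\C^2\oplus(\C^2)^*$. We have $\mathrm{Spin}(W)=\mathrm{SL}(V^r)\times \mathrm{SL}(V^b)$, and $W\simeq V^r\otimes V^b$ as a representation of this group.

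The space $\bigwedge(\C^E\otimes\C^2)$ is the graded tensor product of one copy of $V$ for each edge, and it is the spin module of $\C^E\otimes W$. The operator $\hat g=\bigotimes_e(g^r_e\oplus g^b_e)$ belongs to the spin group and covers $\diag(g^r_e\otimes g^b_e)$. The operator $\hat U=\bigwedge(U\otimes I_2)$ also belongs to the spin group, because $\det(U\otimes I_2)=1$. It covers $U\otimes I_4$, because $U$ is orthogonal.

If an element $s$ of the spin group covers a rotation $R$, then $(\Tr s)^2=\det(1+R)$. Indeed, on a maximal torus both sides equal $\prod_j(t_j^{1/2}+t_j^{-1/2})^2$. So the numerator of \eqref{eq:det} is $(\Tr\hat U\hat g)^2$.

\smallskip
\textbf{Step 2: expansion in loops.} Up to a reordering of graded factors, $\hat U$ is the tensor product of the maps $R_f=\bigwedge(U_f\otimes I_2)$. For a triangle $R_f$ is a sign on each color. For a quadrangle it is a map $V\otimes V\to V\otimes V$. It commutes with the diagonal action of the connected group $\mathrm{Spin}(W)$, because $U_f\otimes I_4$ commutes with $I_2\otimes \mathrm{SO}(W)$.

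By the invariant theory of $\mathrm{SL}_2$, the maps with this property have a basis indexed by the ten local configurations. A turning arc of color $c$ stands for the identity of $V^c$. In a crossing, one arc contracts the two entering sides by the symplectic form, and the other arc creates the dual form on the exiting sides. The entries of such a basis element are $\pm1$ at the marks given by orientations of its arcs, and $0$ elsewhere.

Each local configuration has an orientation whose marks arise from no other configuration. At these marks the entry of $R_f$ has modulus $\omega_f(S_A)\omega_f(S_B)$, which is the local weight by \eqref{eq:local}. Hence the coefficients of $R_f$ in the basis are the local weights, up to signs.

The signs due to reordering depend only on the colors. Moving a matrix of $\SL$ across the symplectic form inverts it. Therefore
\[
\Tr\hat U\hat g=\sum_\sigma s(\sigma)\,w(\sigma)\prod_{\gamma}\tr g(\gamma),
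\]
with signs $s(\sigma)=\pm1$ that do not depend on $g$.

\smallskip
\textbf{Step 3: the signs.} For $g=1$ the left side is $\det(1+U)^2$. By Lemma~\ref{le:U} and \eqref{eq:local}, this equals $\sum_\sigma 2^{|\sigma|}w(\sigma)$. So every $s(\sigma)$ is $+1$, and \eqref{eq:det} follows.
\end{proof}

Suppose that $g^r_e\otimes g^b_e=1+N_e$ with $N_e^2=0$, and let $N=\diag(N_e)$. Dividing the determinants, and then factoring out the unipotent matrix $1+\frac12N$, we obtain
\begin{equation}\label{eq:nil}
\tau(g)^2=\det\big(1+\tfrac12((1+\Gamma)\otimes I_4) N\big)=\det\big(1+\tfrac12(\Gamma\otimes I_4) N\big).
\end{equation}

\section{Decoupling on isoradial graphs}\label{sec:iso}

\subsection{Critical weights and laminations}

Consider a tiling of the plane by rhombi of side $\delta$, with all angles in a fixed interval $[\theta_0,\pi-\theta_0]$, $\theta_0>0$. Color its vertices black and white alternately. A simple cycle of black diagonals encloses a region $\Omega^\delta$ and defines a discrete domain, whose triangles are half-rhombi. A rhombus with angle $2\theta_f$ at its white vertices gets the \textit{critical weights}
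\[
a_f=\cos\theta_f,\qquad b_f=\sin\theta_f.
\]
The tiling may vary with $\delta$. We assume that the $\Omega^\delta$ are uniformly bounded and converge in the Carath\'eodory sense to a simply connected domain $\Omega$. We write $\LL^\delta_r$ and $\LL^\delta_b$ for the red and blue loops.

Nested $\CLE$ is a conformally invariant random family of disjoint simple loops \cite{SW}. Almost surely it avoids any given point, and in the disc it has finitely many loops above any given diameter.

Let $\Lambda$ be a finite set of \textit{punctures}. The \textit{lamination} of a family of disjoint simple loops is the isotopy class in $\C\setminus\Lambda$ of the union of those loops that surround at least two punctures. On the lattice, each puncture is replaced by a nearest black vertex.

\begin{Theo}\label{theo:iso}
Let $\Lambda_r,\Lambda_b\subset\Omega$ be disjoint finite sets. The pair formed by the lamination of $\LL^\delta_r$ around $\Lambda_r$ and the lamination of $\LL^\delta_b$ around $\Lambda_b$ converges in law to the corresponding pair for two independent nested $\CLE$ in $\Omega$.
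\end{Theo}

We use two known results. Call a representation $\rho:\pi_1(\C\setminus\Lambda)\to\SL$ \textit{unipotent} if the loop around each puncture has trace $2$. For a lamination $L$ with $|L|$ loops, put $f_L(\rho)=\prod_{\gamma\in L}\tr\rho(\gamma)$.
\begin{enumerate}
\item[(K1)] There are a compact set of unipotent representations and a constant $C$ with the following property. For every finite sum $f=\sum_Lp_Lf_L$, each $|p_L|$ is at most $C$ times the maximum of $|f|$ on that set \cite[Theorem~1.4]{BC}.
\item[(K2)] The laminations of the double dimer model on the Temperleyan half-plane $\delta\Z^2\cap\HH$ converge in law to those of nested $\CLE$ in $\HH$ \cite{Dubedat,BC,BW}; see \cite[Theorem~4.2]{BI}.
\end{enumerate}

\subsection{The kernel}

For an edge $e$, let $z_e$ be its midpoint and $\vec e$ the vector from its white end to its black end. Put $d_e=\max(\delta,\dist(z_e,\partial\Omega^\delta))$. Let $\varphi:\Omega\to\HH$ be a conformal map. The following estimates are proved in Appendix~\ref{app:kernel} by the methods of \cite{CS12}. On the square lattice the first one goes back to \cite{HS}.

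\begin{Prop}\label{prop:kernel}
\begin{enumerate}
\item Uniformly for $(z_e,z_{e'})$ in compact subsets of $\Omega^2$ away from the diagonal,
\[
\Gamma(e,e')=\pm\frac2\pi\Re\bigg(\frac{\xi_e\,\xi_{e'}}{\varphi(z_e)-\varphi(z_{e'})}+\frac{\xi_e\,\overline{\xi_{e'}}}{\varphi(z_e)-\overline{\varphi(z_{e'})}}\bigg)+o(\delta),\qquad \xi_e^2=\pm i\,\vec e\,\varphi'(z_e).
\]
The two signs are fixed, and the square root $\xi_e$ is determined by $\eta_e$.
\item There is $\beta>0$ such that $\Gamma(e,e')^2\le C(s)\,\delta^2(d_ed_{e'})^{\beta-1}$ whenever $|z_e-z_{e'}|\ge s\ge4d_{e'}$.
\item There is a kernel $\Gamma_0$ on the whole tiling, with $|\Gamma_0(e,e')|\le C\delta/|z_e-z_{e'}|$, such that $|\Gamma-\Gamma_0|(e,e')\le C\delta/d_{e'}$ whenever $|z_e-z_{e'}|\le d_{e'}/2$. It solves the same local equations as $\Gamma$.
\end{enumerate}
\end{Prop}

\subsection{Factorization of the determinant}

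We need one algebraic identity \cite{KK}. To a cyclic order $(z_1,\dots,z_k)$ of distinct complex variables, attach the function $\prod_{i}(z_i-z_{i+1})^{-1}$, where $z_{k+1}=z_1$.

\begin{Le}\label{le:shuffle}
Fix a cyclic order on $p\ge1$ red variables and one on $q\ge2$ blue variables. The sum of these functions, over all cyclic orders of the $p+q$ variables that induce the two given ones, is zero.
\end{Le}

\begin{proof}
We use induction on $p$. As a function of one red variable $z$, the sum vanishes at infinity and has at most simple poles at the other variables. At a blue variable the residues cancel in pairs, by exchanging it with $z$ in the orders where the two are adjacent. At a red variable the residue is a multiple of the sum with $z$ removed, which is zero by induction. So the sum vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:iso}]
\textbf{Step 1: cuts.} A \textit{cut} is a simple oriented path or cycle in $E$. Along it, put $\epsilon_e=1$ if $e$ is run from white to black, and $\epsilon_e=-1$ otherwise. Take disjoint cuts $c_j$, each with a color and a nilpotent $2\times2$ matrix $N_j$. For $e\in c_j$, let the matrix $g_e$ of that color be $1+\epsilon_eN_j$. All other matrices are the identity. We also write $N_j$ for $N_j\otimes I_2$ or $I_2\otimes N_j$, according to the color.

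If the cuts join the punctures to the boundary, they define a pair of unipotent representations, and every pair arises in this way. The function $\tau(g)$ is then the finite sum
\begin{equation}\label{eq:expand}
\tau^\delta(\rho_r,\rho_b)=\sum_{L,L'}2^{-|L|-|L'|}\,\PP^\delta(L,L')\,f_L(\rho_r)f_{L'}(\rho_b),
\end{equation}
where $\PP^\delta(L,L')$ is the probability of the pair of laminations.

We choose the cuts as follows. Take disjoint discs in $\Omega$, each touching $\partial\Omega$ at a single point $y_j$. Take disjoint smooth paths $c_j$ from the punctures to the points $y_j$, each ending with a radius of its disc. We normalize $\varphi$ so that the paths $\varphi(c_j)$ have finite endpoints. For small $\eps>0$, the discrete cut follows $c_j$ within distance $O(\delta)$ until it is at distance $\eps$ from $y_j$. It then follows the segment to a nearest point of $\partial\Omega^\delta$; we call this part its \textit{tail}. The function $\tau^\delta$ does not depend on $\eps$. For small $\delta$,
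\begin{equation}\label{eq:tails}
\sum_{e\in c_j}\delta\, d_e^{\beta-1}\le C,\qquad \sum_{e\text{ in a tail}}\delta\, d_e^{\beta-1}\le C\eps^\beta .
\end{equation}

\textbf{Step 2: a uniform bound.} Every nilpotent $2\times2$ matrix has the form $vv^TJ$ with $v\in\C^2$, where $J$ is the symplectic matrix. Thus on $\C^4$ we can write $N_j=V_jW_j$ with $W_jV_j=0$, where $V_j$ and $W_j$ are linear in a vector $v_j$. By \eqref{eq:nil},
\[
(\tau^\delta)^2=\det(1+\KK),\qquad \KK(e,e')=\tfrac12\epsilon_{e'}\Gamma(e,e')\,W_jV_{j'}\quad(e\in c_j,\ e'\in c_{j'}).
\]
The blocks with $j=j'$ vanish, so only distant edges interact and $\Tr\KK=0$. By Proposition~\ref{prop:kernel} and \eqref{eq:tails}, the Hilbert-Schmidt norm $\|\KK\|_2$ is bounded for bounded $(v_j)$. The entries that involve a tail contribute $O(\eps^\beta)$ to $\|\KK\|_2^2$.

Hence $|\tau^\delta|^2\le\exp(\frac12\|\KK\|_2^2)$, and the polynomials $\tau^\delta$ in $(v_j)$ are locally uniformly bounded. Near $v=0$ the series
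\begin{equation}\label{eq:log}
\log\tau^\delta=\frac12\sum_{k\ge2}\frac{(-1)^{k-1}}k\Tr\KK^k
\end{equation}
converges uniformly in $\delta$. By Vitali's theorem, convergence of its terms implies locally uniform convergence of $\tau^\delta$ for all $v$.

\smallskip
\textbf{Step 3: the traces.} With cyclic indices,
\[
\Tr\KK^k=\sum_{j_1,\dots,j_k}\tr_{\C^4}(N_{j_1}\cdots N_{j_k})\sum_{e_i\in c_{j_i}}\ \prod_{i=1}^k\tfrac12\epsilon_{e_i}\Gamma(e_i,e_{i+1}),
\]
and only words with $j_i\ne j_{i+1}$ contribute. Removing the tails changes this by $O(\eps^{\beta/2})$.

Insert the first item of Proposition~\ref{prop:kernel} and expand the real parts. Each edge $e$ then carries one of the factors $\epsilon_e\xi_e^2$, $\epsilon_e\overline{\xi_e^2}$ or $\epsilon_e|\xi_e|^2$, times a smooth function of $z_e$. The first two give Riemann sums for $\pm i\,d\varphi$ and $\mp i\,d\overline\varphi$. The third equals $\epsilon_e\delta|\varphi'(z_e)|$, and it disappears in the limit because $\epsilon_e$ alternates along the cut.

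Let $\mathcal C_j$ consist of $\varphi(c_j)$ and of its mirror image in $\R$ with the opposite orientation. Letting $\delta\to0$ and then $\eps\to0$, we get
\begin{equation}\label{eq:traces}
\Tr\KK^k\to\kappa^k\sum_{j_1,\dots,j_k}\tr_{\C^4}(N_{j_1}\cdots N_{j_k})\,I(j_1,\dots,j_k),\qquad
I=\int_{\mathcal C_{j_1}}\!\!\cdots\int_{\mathcal C_{j_k}}\prod_{i=1}^k\frac{dz_i}{z_i-z_{i+1}},
\end{equation}
where $\kappa=\pm1/(2\pi i)$. The integrals are invariant under deformations of the cuts that keep them disjoint, even if their ends slide on $\R$. The same computation applies to closed cuts and to cuts with both ends in the bulk.

\smallskip
\textbf{Step 4: mixed words cancel.} The trace on $\C^4$ of a word is the product of the traces on $\C^2$ of its red subword and its blue subword. Suppose that both are non-empty. The product vanishes unless each subword has length at least two and has distinct cyclically consecutive letters. For such subwords, every way of interleaving them gives a non-singular integral.

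Since traces and integrals are invariant under cyclic rotation, we may group the words by their two cyclic subwords. The total integrand of a group is a multiple of the sum in Lemma~\ref{le:shuffle}, so it is zero. The remaining words of \eqref{eq:log} have a single color. Therefore, locally uniformly,
\begin{equation}\label{eq:factor}
\tau^\delta(\rho_r,\rho_b)-\tau^\delta(\rho_r,1)\,\tau^\delta(1,\rho_b)\to0 .
\end{equation}

\textbf{Step 5: one color.} For a word of one color, $\tr_{\C^4}=2\tr_{\C^2}$. So $\log\tau^\delta(1,\rho)$ converges near $v=0$ to
\begin{equation}\label{eq:series}
\sum_{k\ge2}\frac{(-1)^{k-1}}k\,\kappa^k\sum_{j_1,\dots,j_k}\tr(N_{j_1}\cdots N_{j_k})\,I(j_1,\dots,j_k).
\end{equation}
We compare this with the Temperleyan half-plane, with punctures at the images under $\varphi$. There the same expectation is $\det(1+(K_g-K)K^{-1})$ \cite{Kenyon,Dubedat}. Here $K(w,b)=b-w$ for adjacent white and black vertices, and $K_g$ is $K$ multiplied by the connection. For $b$ and $w$ at a macroscopic distance, up to the boundary,
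\[
K^{-1}(b,w)=\frac1{2\pi}\Big(\frac1{b-w}-\frac{s_b}{\bar b-w}-\frac{s_w}{b-\bar w}+\frac{s_bs_w}{\bar b-\bar w}\Big)+O(\delta),
\]
where $s=\pm1$ is the parity of the row \cite[Section~2]{BI}.

Use cuts made of finitely many horizontal and vertical segments of the dual lattice. An edge crossed by a step $dz$ carries the factor $\pm i\,dz$, times one of $1$, $s_bs_w$, $-s_b$, $-s_w$. We have $s_bs_w\,dz=-d\bar z$, while $s_b$ and $s_w$ alternate along each segment. So Steps 2 and 3 apply, and give \eqref{eq:series} with a constant $\kappa'=\pm1/(2\pi i)$.

The sign is forced by gauge invariance. Take two short cuts $c_1,c_2$ in the bulk with $I(1,2)\neq0$, and a closed cut $c_0$ that surrounds $c_1$ only. In both models, the effect of $c_0$ is to conjugate $N_1$ by $1+N_0$, with a common convention for holonomies. Compare the terms of \eqref{eq:series} that are trilinear in $N_0,N_1,N_2$. This gives $\kappa^3\alpha=\kappa^2\alpha'$, where $\alpha$ and $\alpha'$ do not depend on the model, and $\alpha'$ is a non-zero multiple of $\tr([N_0,N_1]N_2)\,I(1,2)$. We can choose the matrices so that $\alpha'\neq0$. Since $\kappa'$ satisfies the same equation, $\kappa=\kappa'$.

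\smallskip
\textbf{Step 6: conclusion.} The difference between $\tau^\delta(1,\rho)$ and its half-plane analogue tends to zero locally uniformly. By (K1), (K2) and conformal invariance, the blue lamination converges in law to that of $\CLE$ in $\Omega$. The same holds for the red one by symmetry. Finally, apply (K1) to \eqref{eq:factor}, first in $\rho_r$ and then in $\rho_b$. By \eqref{eq:expand}, the difference between $\PP^\delta(L,L')$ and the product of its marginals tends to zero.
\end{proof}

\section{Convergence of the loops as curves}\label{sec:curves}

In this section all the rhombi are translates of a single one, of fixed shape, whose diagonals are parallel to the axes. This is the square lattice with the integrable weights $\sin^2\theta$, $\cos^2\theta$, $\sin\theta$, $\cos\theta$, $\sin\theta\cos\theta$ of \cite{WN,Melotti}, for any $\theta\in(0,\frac\pi2)$. Constants may depend on $\theta$. The distance between two loops is the infimum of their uniform distance over all reparametrizations, in either direction.

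\begin{Theo}\label{theo:curves}
Let $K\subset\Omega$ be compact and let $\eps>0$. For small $\delta$, one can couple $(\LL^\delta_r,\LL^\delta_b)$ with two independent nested $\CLE$ $(\LL_r,\LL_b)$ in $\Omega$ so that the following holds with probability at least $1-\eps$.

For each color $c$ there is a partial one-to-one matching between $\LL^\delta_c$ and $\LL_c$. It involves every loop of either family that meets $K$ and has diameter larger than $\eps$, and matched loops are at distance at most $\eps$.
\end{Theo}

Laminations do not detect long thin loops, thin fingers or backtracking. We exclude these by arm estimates, which we write for the blue loops.

\subsection{Boxes and the chessboard norm}

Until the end of Section~\ref{sec:arms} we use linear coordinates in which the black vertices form $\Z^2$, with the sup distance. For $x\in\Z^2$ and an integer $r\ge1$, the sides of the \textit{box} $Q(x,r)=x+[-r,r]^2$ run along black diagonals.

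We split each face cut by a side into two quadrangles, by adding a white vertex in the middle of the diagonal. Give both halves the parameter $a'\in(0,1)$ with $2a'/(1+a'^2)=a_f$. Summing over the two new edges gives back $(1+a'^2)\,\omega_f$, so the law of the marks is unchanged. The boundary of the box is now a cycle of edges, which we call its \textit{legs}. Loops are always drawn in the unsplit graph.

A \textit{tensor} on a box is a real function of the marks of its legs. The \textit{plain} tensor $\one$ is the sum of $\prod_f\omega_f(S_A)\omega_f(S_B)$, over the marks of the inner edges, where $f$ runs over the faces of the box. Consider boxes with disjoint interiors in $\Omega^\delta$ or in a torus. We write $\langle T_1\cdots T_p\rangle$ for the partition function in which their plain tensors are replaced by $T_1,\dots,T_p$, divided by the plain partition function.

We say that $T$ has \textit{charges} $(q_A,q_B)$ if, on its support, the number of exiting legs in $S_A$ minus the number of entering ones is $q_A$, and likewise for $B$. Reflection in a side of a box preserves the colors of the vertices and the weights $\omega_f$. It thus acts on tensors, and it reverses their charges.

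For even $m$, tile a torus by $m\times m$ copies of a box, and place in them the copies of $T$ obtained by successive reflections. Put
\[
\|T\|_m=\langle T\cdots T\rangle^{1/m^2}.
\]
This is invariant under reflections of $T$, and $\|\one\|_m=1$.

\begin{Le}\label{le:chess}
On this torus, $|\langle T_1\cdots T_{m^2}\rangle|\le\prod_j\|T_j\|_m$. In particular $\|\cdot\|_m$ satisfies the triangle inequality. If an operator $O$ acts only on the marks of one side, then $\|OT\|_m\le\|O\|\,\|T\|_m$, where $\|O\|$ is its norm on $\ell^2$.
\end{Le}

\begin{proof}
This is the chessboard argument of \cite{FILS}. The partition function is the trace of a product of $m$ row operators, and reflecting a row transposes its operator. H\"older's inequality for the Schatten norm of order $m$ bounds the trace by the geometric mean of the partition functions in which one row is repeated by reflection. The same argument for columns gives the first claim. The triangle inequality follows by multilinearity.

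Up to normalization, $\|T\|_m^m$ is the Schatten norm of the row made of $m$ reflected copies of $T$. If $O$ acts on the top or bottom side, this row is multiplied by a tensor product of $m$ copies of $O$, which has norm $\|O\|^m$. For the other sides we use columns.
\end{proof}

We now allow the orientation of blue loops to reverse. Let $\sigma$ be a loop configuration in the uncut faces of a box. Let $D$ be a set of blue edges that have uncut faces on both sides, each labeled as a \textit{source} or a \textit{sink}. Orient the arcs of $\sigma$ so that the orientation reverses exactly on $D$, pointing away from sources and towards sinks. Summing over these orientations with weight $w(\sigma)$, and completing with the plain half-faces, gives a tensor $T_{\sigma,D}$. If there are $k$ more sources than sinks, its charges are $(k,-k)$.

A tensor is \textit{decorated} if
\[
T=\sum_{\sigma,D}p(\sigma,D)\,T_{\sigma,D},\qquad p\ge0,\quad\sum_Dp(\sigma,D)\le1\ \text{ for each }\sigma .
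\]
A loop that meets $D$ has one admissible orientation if sources and sinks alternate along it, and none otherwise. So by \eqref{eq:local}, decorated tensors satisfy
\begin{equation}\label{eq:decor}
\langle T_1\cdots T_p\rangle=\EE\bigg[\sum_{D_1,\dots,D_p}\ \prod_jp_j(\sigma,D_j)\ 2^{-\#\{\text{loops meeting }\bigcup_j D_j\}}\ 1_{\{\text{sources and sinks alternate}\}}\bigg].
\end{equation}
In particular,
\begin{equation}\label{eq:decnorm}
\|T\|_m\le1\quad\text{for every decorated tensor }T.
\end{equation}

\subsection{A comparison lemma}

The next lemma is the main estimate. Its first part transfers bounds from the torus to an arbitrary domain. Its second part gives the cost of carrying charge over a long distance.

\begin{Le}\label{le:compare}
There is a constant $C_0$ such that the following holds.
\begin{enumerate}
\item If $Q(x,C_0r)\subset\Omega^\delta$ and $T$ is a tensor on $Q(x,r)$ with zero charges, then $|\langle T\rangle|\le C\|T\|_8$ in $\Omega^\delta$.
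\item In a square torus of side at least $\rho$, take $p$ boxes of radius $r$ at mutual distances at least $\rho\ge100r$. Let $k$ be even, and let the $T_j$ be non-negative tensors with charges $\pm(k,-k)$. Then
\[
\langle T_1\cdots T_p\rangle\le C_p\,\frac{(C_p\,r/\rho)^{pk}}{(pk)!}\ \prod_j\|T_j\|_8 .
\]
\end{enumerate}
\end{Le}

\begin{proof}
\textbf{Step 1: Grassmann integrals.} For each of the two flavors $A,B$ and each edge, take anticommuting variables $\psi_e,\bar\psi_e$, with the weight $\exp(\bar\psi(1+U)\psi)$. The faces of a box involve the variables $\psi_e$ of its entering legs and $\bar\psi_e$ of its exiting legs. Integrating out its inner edges leaves
\[
\hat\one=c\,\exp(\bar\psi\,\Sigma\,\psi),\qquad c>0,
\]
where $\Sigma$ is a Schur complement of $U$, the same for both flavors. The matrix $\Sigma$ is orthogonal. Indeed, $\Sigma u$ is defined by the existence of a vector $y$ on the inner edges such that $U$ maps $(u,y)$ to $(\Sigma u,-y)$.

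Write a set of legs as the product of its variables in cyclic order, starting at a corner, with flavor $A$ first. This turns a tensor $T$ into a polynomial $\hat T$. We use Kasteleyn's theorem in its form for monomers on the boundaries of faces; see \cite{CR,Bravyi}. It says that the signs of the leg variables can be fixed once and for all so that the following holds for tensors with even charges. In the plane, replacing each $\hat\one$ by $\hat T_j$ in the integral gives the modified partition function, up to a global sign. (An even set of monomers on a face can be joined by non-crossing auxiliary edges, and the Kasteleyn orientation extends to these edges according to the cyclic order.)

On a torus, the same theorem gives each flavor an extra sign. It depends on the class $h\in(\Z/2)^2$ formed by the parities of the numbers of crossings with two seams, which we choose away from the boxes. For periodic variables the sign is $-1$ exactly when $h\neq0$, because a non-contractible simple curve has turning number zero. The three other \textit{sectors}, which are antiperiodic in at least one direction, multiply this sign by the non-trivial characters of $h$. The sum of the signs over these three sectors is $3$ if $h=0$ and $1$ otherwise.

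We draw two consequences. First, for non-negative tensors, the partition function is at most the sum of the absolute values of the integrals over the non-periodic sectors. The plain integral of each sector is at most the plain partition function in absolute value. So it suffices to prove the second item for the normalized Gaussian expectation in a non-periodic sector.

Second, on the torus made of $8\times8$ copies of a box, there is a non-periodic sector whose plain integral is at least one third of the partition function, for each flavor. Let $\langle\cdot\rangle_*$ be the normalized expectation in this sector. The sign of $h$ is a linear combination of the characters of $h$, and each character acts by isometries on the sides of the boxes along the seams. By Lemma~\ref{le:chess},
\begin{equation}\label{eq:ref}
|\langle \hat T/\hat\one\rangle_*|\le C\|T\|_8 .
\end{equation}
The left side vanishes for a tensor with non-zero charges.

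\smallskip
\textbf{Step 2: derivatives are bounded.} Let $u$ be a real vector on the entering legs, or on the exiting legs, of one flavor. Let $\partial_u$ be the corresponding derivative, and define $\nabla_uT$ by
\[
\widehat{\nabla_uT}=\hat\one\,\partial_u(\hat T/\hat\one).
\]
This operator is $\partial_u$ plus the multiplication by a linear form with coefficients $\pm\Sigma u$ or $\pm\Sigma^Tu$. It changes one charge by one unit.

Split both terms according to the four sides. By the canonical anticommutation relations, each of the eight pieces is an operator of norm at most $\|u\|_2$ on one side, multiplied by parity operators on the sides. Lemma~\ref{le:chess} gives
\begin{equation}\label{eq:nabla}
\|\nabla_uT\|_8\le8\|u\|_2\,\|T\|_8 .
\end{equation}

\textbf{Step 3: change of covariance.} Put $P_j=\hat T_j/\hat\one$. In both items we must bound the Gaussian expectation of $P_1\cdots P_p$. On the legs, let $X$ be the covariance of the ambient graph minus the direct sum of the covariances of $\langle\cdot\rangle_*$ for the $p$ boxes. By Wick's rule, the expectation equals
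\[
\big\langle e^{\Delta_0}e^{\Delta_1}P_1\cdots P_p\big\rangle_*^{\otimes p}.
\]
Here $\Delta_0+\Delta_1=\sum\pm X(e,e')\,\partial_{\bar\psi_{e'}}\partial_{\psi_e}$, summed over both flavors. The operator $\Delta_0$ contains the blocks $X_{jj}$ within one box, and $\Delta_1$ contains the blocks $X_{ij}$ between different boxes.

In Appendix~\ref{app:torus} we show that their trace norms satisfy
\begin{equation}\label{eq:nuclear}
\|X_{jj}\|_1\le C,\qquad \|X_{ij}\|_1\le Cr/\rho\quad(i\ne j).
\end{equation}
By singular value decomposition, each block contributes a sum $\sum_ls_l\,\partial_{u_l}\partial_{v_l}$, with unit vectors $u_l,v_l$ and $\sum_ls_l$ at most its trace norm. Expand the exponentials, and apply \eqref{eq:nabla} and \eqref{eq:ref} in each box. The terms of order $t$ in $\Delta_1$ contribute at most
\[
C_p\,\frac{(C_p\,r/\rho)^t}{t!}\prod_j\|T_j\|_8 .
\]
For $p=1$ there is no $\Delta_1$, and this proves the first item.

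For the second item, a term vanishes unless all the charges of all the boxes have been brought to zero. Their absolute values add up to $2pk$. A factor of $\Delta_0$ changes no charge, and a factor of $\Delta_1$ changes two charges by one unit. So only $t\ge pk$ contributes, and summing over $t$ gives the claim.
\end{proof}

\subsection{Arm estimates}\label{sec:arms}

An \textit{arc} now means a subpath of a blue loop. Consider the maximal non-closed arcs in the uncut faces of $Q(x,2r)$ that cross an edge of $Q(x,r)$, and let $\nu(x,r)$ be their number. In each of them choose one such edge, its \textit{representative}, by a rule that depends only on that arc.

Let $\mathcal A_k(x,r,R)$ be the event that there are $k$ disjoint arcs, each of which meets $Q(x,r)$ and has both ends outside $Q(x,R)$. Thus $\mathcal A_2$ is a four-arm event. We call $Q(x,R)$ \textit{deep} if $Q(x,(C_0+3)R)\subset\Omega^\delta$.

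\begin{Prop}\label{prop:arms}
For every deep box $Q(x,R)$, every $k$, and every $r\le R/2$,
\[
\PP\big(\nu(x,R)\ge k\big)\le Ce^{-k},\qquad
\PP\big(\mathcal A_2(x,r,R)\big)\le C\Big(\frac rR\Big)^2\log^4\frac Rr .
\]
\end{Prop}

\begin{proof}
\textbf{Step 1: a bound with few arcs.} Let $Q(x,R)$ be deep and $R$ large. Put $\rho=\lfloor R/20\rfloor$ and $s=\lfloor\rho/100\rfloor$, and suppose that $r\le\rho/1000$. Cover $\partial Q(x,10\rho)$ by a bounded number of boxes $Q(y,s)$ centered on it. Run every loop counterclockwise. Each arc that realizes $\mathcal A_k(x,r,R)$ then visits one of these boxes before it visits $Q(x,r)$.

Fix two of the centers $y_1,y_2$, possibly equal, an even number $k=k_1+k_2$, and $M\ge k$. Let $\mathcal B$ be the event that
\begin{itemize}
\item $\mathcal A_k(x,r,R)$ is realized by arcs of which $k_1$ visit $Q(y_1,s)$, and the other $k_2$ visit $Q(y_2,s)$, before they visit $Q(x,r)$;
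\item $\nu(x,r)$, $\nu(y_1,s)$ and $\nu(y_2,s)$ are at most $M$.
\end{itemize}
We claim that
\begin{equation}\label{eq:key}
\PP(\mathcal B)\le C\binom Mk\binom M{k_1}\binom M{k_2}\frac{(Cr/R)^k}{k!}.
\end{equation}

Choose a grid of boxes of radius $\rho$, called cells, whose lines are at distance at least $\rho/4$ from $x,y_1,y_2$. This is possible because each point excludes about a quarter of the shifts in each coordinate. Consider the block of $13\times13$ cells centered at the cell of $x$. It contains $Q(y_1,2s)$ and $Q(y_2,2s)$, and these lie outside the central cell.

Define a decorated tensor $T_0$ on $Q(x,2r)$ as follows. If $\nu(x,r)\le M$, each set of $k$ representatives is declared a set of sources, with $p=\binom Mk^{-1}$. Otherwise $p=0$. In the cell or cells of $y_1$ and $y_2$, choose in the same way $k_1$ and $k_2$ distinct representatives as sinks, with the factors $\binom M{k_1}^{-1}$ and $\binom M{k_2}^{-1}$. Everything else is plain. This gives a tensor $T$ on the block with zero charges.

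On $\mathcal B$, each of the $k$ arcs contains a representative of the relevant box $Q(y_i,s)$, followed by a representative of $Q(x,r)$. For this choice, sinks and sources alternate along every loop. So \eqref{eq:decor} gives
\[
\PP(\mathcal B)\le2^k\binom Mk\binom M{k_1}\binom M{k_2}\langle T\rangle .
\]

By the first item of Lemma~\ref{le:compare}, $\langle T\rangle\le C\|T\|_8$. The torus that defines this norm consists of $m\times m$ cells, with $m=104$. By Lemma~\ref{le:chess} and \eqref{eq:decnorm}, $\|T\|_8$ is at most the norm $\|\cdot\|_m$ of the tensor of the central cell.

The $m^2$-th power of that norm is a torus expectation of $m^2$ reflected copies of $T_0$, at mutual distances at least $\rho/4$. By the second item of Lemma~\ref{le:compare} and \eqref{eq:decnorm}, it is at most $C(Cr/\rho)^{m^2k}/(m^2k)!$. Since $(m^2k)!\ge(k!)^{m^2}$, this proves \eqref{eq:key}.

\smallskip
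\textbf{Step 2: the number of arcs.} Let $\pi(k)$ be the maximum of $\PP(\nu(x_0,R_0)\ge k)$ over all deep boxes of $\Omega^\delta$. Boxes of bounded radius have bounded $\nu$, so for large $k$ we may assume that $R_0$ is large. Put $R=\lfloor R_0/3\rfloor$ and $r=\lfloor\rho/1000\rfloor$, with $\rho$ as in Step 1.

Each arc counted by $\nu(x_0,R_0)$ contains a subarc that crosses from $Q(x_0,R_0)$ to within distance $1$ of $\partial Q(x_0,2R_0)$. Halfway it meets one of a bounded number of boxes $Q(x,r)$, and both its ends are outside $Q(x,R)$. By the pigeonhole principle, if there are $k$ such arcs, then $k'=2\lfloor ck\rfloor$ of them share the same $x$ and the same $y_1$. Here $c>0$ is a constant. All the boxes involved are deep.

Apply \eqref{eq:key} with $k'$ arcs, $k_2=0$, $y_2=y_1$ and $M=2k$. For large $k$ we get
\[
\pi(k)\le C'\pi(2k)+\frac{C^k}{k'!}\le C'\pi(2k)+Ce^{-2k}.
\]
The graph is finite, so $\pi(2^jk)=0$ for large $j$. Iterating gives $\pi(k)\le Ce^{-k}$, with a constant that does not depend on the graph.

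\smallskip
\textbf{Step 3: four arms.} We may assume that $R/r$ is large. Apply \eqref{eq:key} with $k_1=k_2=1$ and $M=\lceil2\log(R/r)\rceil$, and sum over $y_1,y_2$. By Step 2, the probability that one of the counts exceeds $M$ is at most $Ce^{-M}$. Hence $\PP(\mathcal A_2)\le CM^4(r/R)^2+Ce^{-M}$.
\end{proof}

\subsection{From laminations to curves}

\begin{proof}[Proof of Theorem~\ref{theo:curves}]
\textbf{Step 1: a coupling.} We return to Euclidean coordinates. Use the punctures $\Lambda_\infty=\Q^2\cap\Omega$ for the blue loops, and those of a disjoint translate of $\Q^2$ for the red ones. We write the argument for blue. A \textit{rational segment} is a horizontal or vertical segment in $\Omega$ with ends in $\Q^2$.

It suffices to show that every sequence of meshes tending to zero has a subsequence along which the conclusion holds. By Skorokhod's theorem, we can choose a subsequence $\delta_n$ and a coupling with two independent nested $\CLE$ such that, almost surely, the following holds for both colors.
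\begin{enumerate}
\item[(a)] For each compact set in $\Omega$ and each $\eps>0$, the maximal number of disjoint arcs of diameter at least $\eps$ that meet this set is bounded in $n$.
\item[(b)] For each rational segment $I$ and each $h>0$, there is $g>0$ with the following property for large $n$. There is no $z\in I$ with two disjoint arcs that both meet $B(z,g)$ and have their ends outside $B(z,h)$.
\item[(c)] For each finite $\Lambda\subset\Lambda_\infty$, the laminations of $\LL^{\delta_n}_b$ and $\LL_b$ agree for large $n$.
\end{enumerate}
Indeed, the numbers in (a) are tight by the first bound of Proposition~\ref{prop:arms}. Cover $I$ by $O(1/g)$ boxes. By the second bound, the property in (b) fails with probability $O(g\log^4(1/g))$ as $\delta\to0$, so the largest admissible $g$ has almost surely positive limits in law. Property (c) comes from Theorem~\ref{theo:iso}. Countably many compact sets and values of $\eps,h$ suffice.

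The rest of the proof is deterministic. By (a), any sequence of arcs or loops contained in a compact subset of $\Omega$ has a subsequence that converges as curves \cite{AB}.

\smallskip
\textbf{Step 2: long arcs separate punctures.} Let $\gamma_n\in\LL_b^{\delta_n}$ be loops with diameters bounded below, which meet a fixed compact set. Pass to a subsequence along which each puncture is eventually inside $\gamma_n$ or eventually outside. Let $S\subset\Lambda_\infty$ be the set of those inside. Suppose that subarcs of $\gamma_n$ converge to a non-constant curve $\alpha$ in $\Omega$. We claim that every point of $\alpha$ is a limit both of points of $S$ and of points of $\Lambda_\infty\setminus S$.

Take a piece of $\alpha$ with distinct ends, in an arbitrarily small ball around the given point. Its ends lie strictly on opposite sides of a rational horizontal or vertical line. Let $I$ be a short rational segment of this line that contains all its intersections with the piece in its interior. Let $\beta_n$ be the corresponding subarcs of $\gamma_n$, and let $\beta_n'$ be their complements in $\gamma_n$.

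The common ends of $\beta_n$ and $\beta'_n$ stay away from $I$. So by (b) we can divide $I$ into finitely many rational segments, each too short to be approached by both $\beta_n$ and $\beta_n'$. Replace these segments by the nearest segments of black diagonals. The arc $\beta_n$ crosses their union an odd number of times. It therefore crosses one of them an odd number of times, and $\beta'_n$ avoids that one. Thus $\gamma_n$ separates its two ends. The same segment works for infinitely many $n$, so exactly one of its ends is in $S$. This proves the claim.

\smallskip
\textbf{Step 3: the limit is a loop of $\LL_b$.} By (a) such a curve $\alpha$ exists along a subsequence, so $S$ is infinite. Only finitely many loops of $\LL_b$ surround two given points. Applying (c) to an increasing sequence of finite sets, we find a loop $\gamma\in\LL_b$ that surrounds exactly the punctures of $S$. By Step 2, every limit curve $\alpha$ lies on $\gamma$.

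It follows that $\gamma_n$ eventually stays in any given compact neighborhood of $\gamma$ in $\Omega$. Otherwise, arcs leading from near $\gamma$ to the boundary of that neighborhood would have a limit not contained in $\gamma$. So a subsequence of $\gamma_n$ converges to a non-constant closed curve with values in $\gamma$.

Suppose that this curve is not a monotone parametrization of $\gamma$ that goes around once. Lifting it to the universal cover of $\gamma$, we see that some non-trivial arc of $\gamma$ is traced in two disjoint time intervals. An interior point of this arc lies on a rational segment, which contradicts (b). So the subsequence converges to $\gamma$ as curves. For the same reason, two sequences of distinct loops cannot converge to the same $\gamma$.

\smallskip
\textbf{Step 4: the matching.} Conversely, let $\gamma\in\LL_b$. Choose a finite set of punctures, with at least two inside $\gamma$ and one outside, such that no other loop of $\LL_b$ surrounds the same subset. By (c), for large $n$ some discrete loop $\gamma_n$ surrounds this subset and no other of these punctures. Its diameter is bounded below, and it meets a fixed path in $\Omega$ from an inner puncture to an outer one. By Step 3, $\gamma_n\to\gamma$.

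Match in this way the finitely many loops of $\LL_b$ that meet $K$ and have diameter at least $\eps$. Suppose that for infinitely many $n$ an unmatched discrete loop meets $K$ and has diameter larger than $\eps$. By Step 3, a subsequence of these loops converges to one of the matched loops of $\LL_b$, which we have just excluded. So the matching has the required properties for large $n$, and the same is true for the red loops.
\end{proof}

\begin{Rk}
Theorem~\ref{theo:curves} says nothing about discrete loops that leave every compact subset of $\Omega$ entirely. Under Carath\'eodory convergence such loops can be macroscopic, since $\Omega^\delta$ may contain large pockets behind narrow necks. We prove convergence as curves only on the square lattice, because Lemma~\ref{le:chess} needs mirror symmetries. The prediction of \cite{JK} outside the free-fermionic regime is not addressed here.
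\end{Rk}

\appendix

\section{Proof of Proposition~\ref{prop:kernel}}\label{app:kernel}

Let the arcs cross the edges perpendicularly. Then $\eta_e$ is a constant multiple of a square root $\zeta_e$ of $\vec e$, and in a rhombus
\[
U(e',e)=-\Re(\overline{\zeta_{e'}}\,\zeta_e)/\delta.
\]
The two entering sides give an orthogonal basis $(\zeta_{e_1},\zeta_{e_2})$ of $\C$, and so do the two exiting sides.

Fix $e_0$, and write $z_0=z_{e_0}$ and $d=d_{e_0}$. Since $\Gamma=1-2(1+U)^{-1}$, there is a complex function $F$ on the faces such that
\[
\Gamma(e,e_0)=\Re\big(\zeta_eF(f)\big)\qquad\text{for every side }e\ne e_0\text{ of }f,
\]
while $\Re(\zeta_{e_0}F)$ takes the values $1$ and $-1$ on the two sides of $e_0$. Up to a constant phase, this means that $F$ is s-holomorphic away from $e_0$ in the sense of \cite{CS12}.

Define $H$ on the vertices by the rule that it increases by $\Re(\zeta_eF)^2$ from the white end of $e$ to its black end. It is a discrete version of $\frac12\Re\int F^2dz$. In a triangle the two increments are equal, so we may take $H=0$ on the boundary. We use the following facts.
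\begin{enumerate}
\item[(T1)] If a ball of radius $t\ge C\delta$ in $\Omega^\delta$ avoids $e_0$, then $|F|^2\le C\max|H|/t$ in the concentric ball of half the radius, where the maximum is over the larger ball. Moreover $F$ satisfies the corresponding Lipschitz bound \cite[Theorem~3.12]{CS12}.
\item[(T2)] Away from $e_0$, $H$ is subharmonic on the black vertices and superharmonic on the white ones. After a modification of the conductances at the boundary, both parts have zero boundary values \cite[Section~3]{CS12}.
\item[(T3)] The random walks satisfy the weak Beurling estimate. By the discrete Cauchy formula, an s-holomorphic function in a ball is bounded by a constant times its maximum near a surrounding circle \cite{CS11}.
\item[(T4)] The inequality $H\le0$ next to the boundary survives in the limit: a harmonic limit of multiples of $H$ by positive constants cannot be strictly positive in a neighborhood of a boundary point \cite[Remark~6.3]{CS12}.
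\item[(T5)] On the whole tiling there is a function $F_0$ with the same singularity at $e_0$, and
\[
F_0(z)=\frac{\kappa_0\,\zeta_{e_0}}{z-z_0}+O\big(\delta^{3/2}|z-z_0|^{-2}\big),\qquad\kappa_0=\pm\frac{2i}\pi,
\]
with a fixed sign \cite{Kenyon02,CIM}. It defines $\Gamma_0$.
\end{enumerate}

\subsection*{An a priori bound}
Let $M$ be the maximum of $|H|$ outside $B(z_0,d/2)$. We claim that, for all domains,
\begin{equation}\label{eq:apriori}
M\le C\delta/d .
\end{equation}
If $d/\delta$ is bounded, this follows from $|\Gamma|\le1$ and (T2). Otherwise, suppose that it fails along a sequence. Rescale so that $z_0=0$ and $d=1$; then $\delta\to0$ and $M/\delta\to\infty$. Along a subsequence the domains converge in the Carath\'eodory sense to a domain $\Omega_\infty\neq\C$ that contains the unit disc.

By (T1), $F/\sqrt M$ is locally bounded outside $\overline B(0,1/2)$. By (T5), $F_0/\sqrt M\to0$ away from $0$. Since $F-F_0$ has no singularity, (T3) shows that $(F-F_0)/\sqrt M$ is locally bounded in all of $\Omega_\infty$. So along a subsequence, $H/M$ converges away from $0$ to a bounded function $h$ that is harmonic in all of $\Omega_\infty$.

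By (T2) and (T3), $h$ vanishes on the boundary, so $h=0$. But by (T2) the maximum $M$ is attained within $O(\delta)$ of the circle $|z|=1/2$, so $|h|$ reaches $1$ on this circle. This contradiction proves \eqref{eq:apriori}.

\subsection*{The three estimates}
By \eqref{eq:apriori}, (T1) and (T5), both $F$ and $F_0$ are $O(\delta^{1/2}/d)$ near the circle of radius $3d/4$. Applying (T3) to $F-F_0$ gives the third item.

Now let $|z_e-z_0|\ge s\ge4d$. By (T2), the value of $|H|$ at a vertex within distance $\min(d_e,s/10)$ of $z_e$ is at most $M$ times the probability that a random walk reaches $B(z_0,d)$ before the boundary. Apply the Beurling estimate once near $z_e$ and once near $z_0$. This probability is then at most $C(s)(d_ed)^\beta$. Together with (T1) and \eqref{eq:apriori}, this gives the second item. If $d_e=O(\delta)$, we use directly that $\Gamma(e,e_0)^2$ is an increment of $H$.

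For the first item, let $z_0\to w\in\Omega$ and $\zeta_{e_0}/\sqrt\delta\to\zeta$. By the bounds above, $F/\sqrt\delta$ converges along a subsequence to a function $f$ holomorphic in $\Omega\setminus\{w\}$, with a simple pole of residue $\kappa_0\zeta$. The function $h=\frac12\Re\int f^2dz$ vanishes on $\partial\Omega$.

Transport $f\,(dz)^{1/2}$ to $\HH$ by $\varphi$, keeping the same letters. By Schwarz reflection,
\[
f(z)^2=\frac{i\,P(z)}{(z-w)^2(z-\bar w)^2},
\]
where $P$ is a real polynomial of degree at most $2$. By (T4), $P$ has a fixed sign on $\R$. It has no simple zero in $\HH$, because $f$ is single-valued. So $\pm P$ is the square of a real polynomial of degree at most $1$, and the residue determines $f$:
\[
f(z)=\kappa_0\Big(\frac{\zeta}{z-w}+\frac{\iota\,\bar\zeta}{z-\bar w}\Big),
\]
where $\iota\in\{i,-i\}$ is fixed by the sign of $P$. Put $\xi_e=\iota^{-1/2}\zeta_e\,\varphi'(z_e)^{1/2}$. Since $\kappa_0\iota=\pm2/\pi$, the identity $\Gamma(e,e_0)=\Re(\zeta_eF)$ gives the stated formula. All subsequences lead to the same limit, so the convergence is uniform on compact sets. \qed

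\section{Proof of the trace norm bounds \eqref{eq:nuclear}}\label{app:torus}

We use lattice coordinates and choose the $\eta_e$ to be translation invariant. There are four edges in a fundamental domain. Listing the sets $S$ as in Lemma~\ref{le:U} shows that the symbol of $1+U$ has determinant
\[
2-\cos^2\theta\,(z+z^{-1})-\sin^2\theta\,(w+w^{-1}),
\]
up to exchanging $z$ and $w$. Multiplying by the adjugate, we see that a solution of $(1+U)Y=0$ is harmonic on each of the four classes of edges, for the conductances $\cos^2\theta$ and $\sin^2\theta$. In particular it satisfies the usual mean value and gradient estimates.

On the unit torus the determinant vanishes only at $z=w=1$, and it does so quadratically. The adjugate vanishes there too, because constant functions $F$ give a kernel of dimension two. So on a torus of side $\ell$, in a non-periodic sector, $(1+U)^{-1}$ has norm at most $C\ell$ on square-summable functions.

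Let $Y$ be the column of $(1+U)^{-1}$ at $e_0$ on this torus. Let $Y_0$ be the corresponding column in the plane, given by $\Gamma_0$. Take a Lipschitz cutoff $\chi$ at scale $\ell$, equal to $1$ within distance $\ell/4$ of $e_0$ and to $0$ beyond $\ell/3$. Then $(1+U)(Y-\chi Y_0)$ has entries $O(\ell^{-2})$, so its Euclidean norm is $O(1/\ell)$. Hence $\|Y-\chi Y_0\|_2\le C$. By the mean value estimate,
\begin{equation}\label{eq:torus}
|Y-Y_0|\le C/\ell\ \text{ within distance $\ell/5$ of $e_0$},\qquad |Y(e)|\le C/\dist(e,e_0)\ \text{ for }e\neq e_0.
\end{equation}

Consider now the blocks $X_{ij}$ of Lemma~\ref{le:compare}. Splitting faces does not change $(1+U)^{-1}$ on the original edges. Each block solves the homogeneous equations in both variables near the boxes. So its values on the legs are fixed linear combinations of its values on the neighboring original edges.

The reference torus has side $16r$. By \eqref{eq:torus}, and by the third item of Proposition~\ref{prop:kernel} with $C_0$ large, the entries of $X_{jj}$ are $O(1/r)$ within distance $r/10$ of the box. Likewise those of $X_{ij}$ are $O(1/\rho)$ for $i\ne j$.

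Split a block according to the side and the class of the first leg. By the gradient estimate, each piece is a matrix with $O(r)$ rows and columns, whose entries are $O(\mu)$ and whose consecutive rows differ entrywise by $O(\mu/r)$. Here $\mu=1/r$ or $\mu=1/\rho$. Write each row as the first row plus a sum of differences. The piece becomes a matrix of rank one and norm $O(r\mu)$, plus the product of a triangular matrix of ones and the matrix of differences. These two factors have Hilbert-Schmidt norms $O(r)$ and $O(\mu)$. So the trace norm is $O(r\mu)$, which is \eqref{eq:nuclear}. \qed

\begin{thebibliography}{99}\small

\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \textit{Duke Math. J.} 99, 1999.

\bibitem{Potts} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507, 2026.

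\bibitem{BW} T.~Bai and Y.~Wan. On the crossing estimates for simple conformal loop ensembles. \textit{Int. Math. Res. Not.}, 2023.

\bibitem{BC} M.~Basok and D.~Chelkak. Tau-functions \`a la Dub\'edat and probabilities of cylindrical events for double-dimers and CLE(4). \textit{J. Eur. Math. Soc.} 23, 2021.

\bibitem{BI} M.~Basok and K.~Izyurov. Nesting of double-dimer loops: local fluctuations and convergence to the nesting field of CLE(4). arXiv:2501.01574, 2025.

\bibitem{Bravyi} S.~Bravyi. Contraction of matchgate tensor networks on non-planar graphs. arXiv:0801.2989, 2008.

\bibitem{CCK} D.~Chelkak, D.~Cimasoni and A.~Kassel. Revisiting the combinatorics of the 2D Ising model. \textit{Ann. Inst. Henri Poincar\'e D} 4, 2017.

\bibitem{CIM} D.~Chelkak, K.~Izyurov and R.~Mahfouf. Universality of spin correlations in the Ising model on isoradial graphs. \textit{Ann. Probab.} 51, 2023.

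\bibitem{CS11} D.~Chelkak and S.~Smirnov. Discrete complex analysis on isoradial graphs. \textit{Adv. Math.} 228, 2011.

\bibitem{CS12} D.~Chelkak and S.~Smirnov. Universality in the 2D Ising model and conformal invariance of fermionic observables. \textit{Invent. Math.} 189, 2012.

\bibitem{CR} D.~Cimasoni and N.~Reshetikhin. Dimers on surface graphs and spin structures, I and II. \textit{Comm. Math. Phys.} 275, 2007, and 281, 2008.

\bibitem{Dubedat} J.~Dub\'edat. Double dimers, conformal loop ensembles and isomonodromic deformations. \textit{J. Eur. Math. Soc.} 21, 2019.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon. Phase transitions and reflection positivity, I. \textit{Comm. Math. Phys.} 62, 1978.

\bibitem{HS} C.~Hongler and S.~Smirnov. The energy density in the planar Ising model. \textit{Acta Math.} 211, 2013.

\bibitem{JK} J.~L. Jacobsen and J.~Kondev. Transition from the compact to the dense phase of two-dimensional polymers. \textit{J. Stat. Phys.} 96, 1999.

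\bibitem{Kenyon02} R.~Kenyon. The Laplacian and Dirac operators on critical planar graphs. \textit{Invent. Math.} 150, 2002.

\bibitem{Kenyon} R.~Kenyon. Conformal invariance of loops in the double-dimer model. \textit{Comm. Math. Phys.} 326, 2014.

\bibitem{KK} R.~Kleiss and H.~Kuijf. Multigluon cross sections and 5-jet production at hadron colliders. \textit{Nuclear Phys. B} 312, 1989.

\bibitem{Li} Z.~Li. Double-dimer loops in the biased Aztec diamond converge to a diffeomorphic image of nested $\CLE$. arXiv:2611.31210, 2026.

\bibitem{Melotti} P.~Melotti. The free-fermionic $C^{(1)}_2$ loop model, double dimers and Kashaev's recurrence. arXiv:1708.03239, 2017.

\bibitem{HP} OpenAI. The curve scaling limit of half-plane double dimers. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \textit{Ann. of Math.} 176, 2012.

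\bibitem{WN} S.~O. Warnaar and B.~Nienhuis. Solvable lattice models labelled by Dynkin diagrams. \textit{J. Phys. A} 26, 1993.

\bibitem{YZ} C.~N. Yang and S.~C. Zhang. $SO_4$ symmetry in a Hubbard model. \textit{Modern Phys. Lett. B} 4, 1990.

\end{thebibliography}

\end{document}
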